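\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\vp}{\varphi}
\newcommand{\ee}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
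\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Homogeneous instability and Einstein metrics on products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact manifold with positive Ricci curvature admits an Einstein metric of positive scalar curvature once it is multiplied by a suitable compact homogeneous space. More precisely, any metric with positive Bakry--\'Emery Ricci curvature is a smooth limit of orbit spaces of compact Einstein manifolds. The construction rests on a mechanism which produces arbitrarily unstable homogeneous Einstein metrics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The invariant Einstein metrics on a compact homogeneous space $F=G/K$ are the critical points of the scalar curvature among invariant metrics of unit volume. If $\Rc(g)=\rho g$, then the Hessian on invariant TT-tensors is $\frac12(2\rho-\Delta_L)$, where $\Delta_L$ is the Lichnerowicz Laplacian. The metric is called $G$-{\it unstable} when the smallest eigenvalue $\lambda_L^G$ of $\Delta_L$ on these tensors is less than $2\rho$. E.~Lauret and J.~Lauret \cite{LL} determined the stability type of almost all standard Einstein metrics with $G$ simple. This line of work led to the first non-symmetric stable Einstein manifolds with $\rho>0$ (see \cite{SSW, Sch}), although instability is the expected behavior (see \cite{BWZ, Bo2}).

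Instability is also a potential source of new Einstein metrics. Suppose that $B$ is another Einstein manifold with constant $\rho$, that $T$ is an invariant TT-tensor on $F$ with $\Delta_LT=\lambda T$, and that $u$ is an eigenfunction on $B$ with eigenvalue $2\rho-\lambda$. Then $uT$ is an infinitesimal Einstein deformation of $B\times F$. At the next order, such a deformation absorbs a part of the Ricci curvature of $B$. One may therefore ask which manifolds $B$, not necessarily Einstein, can be turned into Einstein manifolds by letting a homogeneous fibre vary over them.

There is a necessary condition, due to Lott \cite[Theorem 2]{Lo}. If a compact group acts isometrically, with only one orbit type, on a compact manifold with $\Rc>0$, then the orbit space has positive {\it Bakry--\'Emery Ricci curvature}
$$
\Rc(g)+\nabla^2f>0,
$$
where $e^{-f}$ is the volume of the orbits. Conversely, this inequality gives a warped product metric with $\Rc>0$ on $B\times S^N$ for large $N$ (see \cite{Lo}). Much less is available for the Einstein equation. The known constructions with $\rho>0$ typically need a special structure, such as a K\"ahler--Einstein base (see \cite{WZ, BGK} and \cite[Chapter 9]{Bss}) or an orbit space of dimension at most two (see \cite{BWZ, Bo1} and the recent \cite{CS, Oz}).

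Our main result says that Lott's condition is the only one.

\begin{theorem}\label{main}
Let $B$ be a compact connected manifold with a metric $g$ and a function $f$ such that $\Rc(g)+\nabla^2f>0$. Then there exist a simply connected product $F$ of spheres and Stiefel manifolds, a transitive action of a compact Lie group $G$ on $F$, and a $G$-invariant Einstein metric of positive scalar curvature on $B\times F$.

Moreover, these can be chosen so that the metric of the orbit space $B$ is arbitrarily $C^\infty$-close to $g$, and the volume of the orbits is, up to a constant factor, arbitrarily $C^\infty$-close to $e^{-f}$.
\end{theorem}

No symmetry or other structure is assumed on $B$. Taking $f=0$ gives the following.

\begin{corollary}\label{cor1}
If a compact connected manifold $B$ admits a metric of positive Ricci curvature, then $B\times F$ admits an Einstein metric of positive scalar curvature for some simply connected compact homogeneous space $F$.
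\end{corollary}

Thus the manifolds which occur as factors of compact Einstein manifolds with $\rho>0$ are exactly those which occur as factors of compact manifolds with $\Rc>0$. Theorem \ref{main} applies, for instance, to:
\begin{enumerate}[{\small $\bullet$}]
\item the connected sum of $k$ copies of $\mathbb CP^2$ (see \cite{SY}), which carries no Einstein metric for $k\geq5$ by the Hitchin--Thorpe inequality;
\item every Fano manifold (see \cite{Y});
\item every homotopy sphere which bounds a parallelizable manifold (see \cite{Wr});
\item every compact simply connected spin $5$-manifold (see \cite{RT}).
\end{enumerate}
Together with Lott's result, it also characterizes orbit spaces.

\begin{corollary}\label{cor2}
A compact connected manifold is the orbit space of an isometric action of a compact group, with only one orbit type, on a compact Einstein manifold with $\rho>0$ if and only if it admits a pair $(g,f)$ with $\Rc(g)+\nabla^2f>0$. The pairs which arise from such actions, with $f$ taken up to an additive constant, are $C^\infty$-dense among all these pairs.
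\end{corollary}

Standard metrics are not unstable enough for our construction. Indeed, $\lambda_L^G\geq0$ for any naturally reductive Einstein metric (see \cite[Section 5]{L}), so the deformations $uT$ above only involve eigenvalues of $B$ which are at most $2\rho$. A key ingredient of the proof is a procedure which doubles the number $2\rho-\lambda_L^G$. Applied over a point, it shows that $\lambda_L^G/\rho$ has no universal lower bound.

\begin{theorem}\label{unst}
For every $k\geq2$ there is a homogeneous Einstein metric on a product $G/K$ of $k$ Stiefel manifolds, with Einstein constant $\rho>0$, such that
$$
\lambda_L^G<(3-2^k)\rho.
$$
\end{theorem}

For the instability of B\"ohm's inhomogeneous Einstein metrics, see \cite{GHP, V}.

\begin{remark}
Our proof gives no bound on $\dim F$, and it does not show that $F$ can be taken to be a single sphere.
\end{remark}

The proof of Theorem \ref{main} goes through the system
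$$
\Rc(g)+\nabla^2f=\rho g+\la d\vp,d\vp\ra, \qquad 2\Delta_f\vp+\nabla U(\vp)=0,
$$
where $\vp$ is a vector valued function and $U$ is a potential. Its non-degenerate solutions persist under perturbations (\S\ref{preli}). In \S\ref{nash-sec} we use Nash's embedding theorem to obtain such a solution on $B$ for some polynomial $U$. In \S\ref{jets-sec} we show that every polynomial occurs in the unfolding of a degenerate critical point of a homogeneous scalar curvature functional. This allows us, in \S\ref{res-sec}, to replace $U$ by a quadratic form, at the price of multiplying $B$ by a homogeneous space. The components of $\vp$ are then eigenfunctions. In \S\ref{stiefel-sec} we show that multiplying by a Stiefel manifold halves their eigenvalue, and that it removes $\vp$ altogether when the eigenvalue is $2\rho$. Both theorems are deduced in \S\ref{proof-sec}.

Several tools are borrowed. The functional behind the system is Perelman's \cite{P}, coupled to a map as in \cite{Mu}. Fibres of very large dimension appear in \cite{P, Lo}, and Einstein metrics on Stiefel manifolds in \cite{J}. The gauge fixing is in the spirit of \cite{DT, H}. The way of avoiding resonances in \S\ref{res-sec} is modelled on the work of Malchiodi and Montenegro \cite{MM}.

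\section{Preliminaries}\label{preli}

Throughout, $M$ is a compact connected manifold without boundary, with an action of a compact Lie group $H$, which may be trivial or disconnected. All unknowns and all their variations are assumed to be $H$-invariant (or equivariant). We set $\Delta_f=\Delta-\la\nabla f,\nabla\cdot\ra$. By the {\it eigenvalues} of $(M,g,f)$ we mean those of $-\Delta_f\geq0$ on all functions, invariant or not. Sobolev spaces are denoted by $H^p$.

\subsection{The equations}
Let $W$ be a Euclidean $H$-module, $U$ an invariant function on an open subset of $W$, and $\rho\geq0$. For $z=(g,f,\vp,c)$, where $\vp:M\to W$ and $c\in\RR$, we put
\begin{equation}\label{S}
\cS(z)=\int_M\big(\Sc+|df|^2+2\rho f-|d\vp|^2+U(\vp)+c\big)e^{-f}d\vol_g-c.
\end{equation}
The gradient of $\cS$ at an invariant $z$ is invariant. Hence $z$ is critical among invariant configurations if and only if $\int e^{-f}d\vol_g=1$ and
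\begin{gather}
\Rc+\nabla^2f=\rho g+\la d\vp,d\vp\ra, \label{E1}\\
2\Delta_f\vp+\nabla U(\vp)=0, \label{E2}\\
\Sc+2\Delta f-|df|^2+2\rho(f-1)-|d\vp|^2+U(\vp)+c=0. \label{E3}
\end{gather}
Here $\la d\vp,d\vp\ra$ is the pull-back of the metric of $W$, and \eqref{E1} comes from the variations which fix the measure $e^{-f}d\vol_g$ (see \cite[\S1]{P}). We call such a $z$ a {\it solution}. A constant added to $U$ is absorbed by $c$, so we discard such constants freely.

The functional is invariant under diffeomorphisms. Thus $d\cS_z\circ\cK_z=0$, where $\cK_zX=(\mathcal L_Xg,Xf,X\vp,0)$ for an invariant vector field $X$.

\subsection{Non-degeneracy}
We need a slightly more general setting. In a {\it gauge functional}, the unknown $z$ consists of $g$, $f$, $c$ and a section of a fixed $H$-vector bundle. The functional is as in \eqref{S}, with the parenthesis replaced by $\Sc$ plus a smooth function of the $1$-jet of $z$. It comes with first order linear operators $\cK_z$, whose coefficients are smooth functions of the $1$-jet of $z$, such that $d\cS_z\circ\cK_z=0$. Convergence of gauge functionals means locally smooth convergence of these functions of the $1$-jet.

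Let $z_0$ be a critical point. We fix the $L^2$ product given by $g_0$ and $e^{-f_0}d\vol_{g_0}$, and let $E(z)$ be the gradient of $\cS$ for this fixed product. Its derivative $E'(z)$ is then symmetric for every $z$. With $\cK=\cK_{z_0}$, we have $\cK^*E'(z_0)=0$ and $E'(z_0)\cK=0$. Put
$$
L=E'(z_0)-\cK\cK^*.
$$

\begin{definition}
The critical point $z_0$ is {\it non-degenerate} if $\Ker E'(z_0)=\Ima\cK$. It is {\it elliptic} if $\cK$ has injective symbol and the second order operator $L$ is elliptic.
\end{definition}

Any critical point of \eqref{S} is elliptic. Indeed, an element $(h,\dot f,\dot\vp)$ in the kernel of the symbol of $L$ at $\xi\neq0$ is killed by the symbols of both $\cK^*$ and $E'(z_0)$. Thus $h(\xi,\cdot)=0$, $\dot\vp=0$ and, by \eqref{E1},
$$
|\xi|^2h+(\tr h-2\dot f)\,\xi\otimes\xi=0.
$$
This forces $h=0$ and $\dot f=0$.

\begin{lemma}\label{ift}
Let $z_0$ be an elliptic non-degenerate critical point of a gauge functional $\cS$.
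\begin{enumerate}[{\rm (i)}]
\item $L:H^{p+2}\to H^p$ is invertible for every $p\in\mathbb Z$.
\item Let $\tilde\cS$ be another gauge functional. It may have additional unknowns, whose components in $z_0$ and $\cK$ are taken to be zero. Suppose that
$$
\tilde E(z)=\cK\cK^*(z-z_0),
$$
that $\tilde E'(z)-\cK\cK^*$ is injective, and that $\tilde\cK_z-\cK:H^1\to L^2$ has small enough norm. Then $z$ is a non-degenerate critical point of $\tilde\cS$.
\item If $\cS_j\to\cS$, then for large $j$ there is a non-degenerate critical point $z_j$ of $\cS_j$, and $z_j\to z_0$ smoothly.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $L$ is elliptic and symmetric, so it is Fredholm of index zero (the constant $c$ adds one unknown and one equation). If $Lv=0$, then $E'(z_0)v$ and $\cK\cK^*v$ are equal and orthogonal, so both vanish. Thus $v\in\Ima\cK\cap\Ker\cK^*=0$, which proves (i).

On $(\Ker\cK)^\perp$ the norm $\|\cK\eta\|_{L^2}$ is equivalent to $\|\eta\|_{H^1}$. In (ii), the form $\la\cK\eta,\tilde\cK_z\eta'\ra$ is therefore coercive on this space. For $\eta=\cK^*(z-z_0)$ we have
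$$
\la\cK\eta,\tilde\cK_z\eta\ra=\la\tilde E(z),\tilde\cK_z\eta\ra=0.
$$
Hence $\eta=0$ and $\tilde E(z)=0$. Let now $v\in\Ker\tilde E'(z)$. By coercivity and elliptic regularity, there is a smooth $\eta'$ with $\cK^*(v-\tilde\cK_z\eta')=0$. Then $v-\tilde\cK_z\eta'$ is killed by $\tilde E'(z)-\cK\cK^*$, so $v=\tilde\cK_z\eta'$.

For (iii), part (i) and the implicit function theorem give solutions $z_j\to z_0$ of $E_j(z)=\cK\cK^*(z-z_0)$ in $H^{p+2}$, for any large $p$, with invertible linearization. They are smooth by ellipticity, and (ii) applies.
\end{proof}

\begin{remark}\label{free}
Suppose that we add to a non-degenerate solution a new field $\psi=0$ with potential $m|\psi|^2$. The Hessian splits. So the result is again non-degenerate, provided that $-\Delta_f\psi=m\psi$ has no nonzero equivariant solution.
\end{remark}

\subsection{Homogeneous fibres}
Let a compact group act transitively on $F$, and let $\hat g$ and $\hat f$ be an invariant metric and an invariant function on $M\times F$. The {\it induced pair} $(g,f)$ on $M$ consists of the quotient metric and of the function given by $e^{-f}=\vol(F)e^{-\hat f}$. The mean curvature vector of the fibres is $-\nabla\log\vol(F)$. O'Neill's formula \cite[9.37]{Bss} and an integration by parts give
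\begin{multline}\label{red}
\int_{M\times F}\big(\Sc_{\hat g}+|d\hat f|^2+2\rho\hat f\big)e^{-\hat f}\\
=\int_M\big(\Sc_g+|df|^2+2\rho f+\Sc_F+2\rho\log\vol(F)-\tfrac14|\Omega|^2-\tfrac14|D\gamma|^2\big)e^{-f}.
\end{multline}
Here $\gamma$ is the metric of the fibres, $D\gamma$ is its derivative along the horizontal distribution, and $\Omega$ is the curvature of this distribution. The norms are taken with $g$ and $\gamma$. Our fibres will be built from the Stiefel manifolds
$$
V_n(\RR^{N+n})=\{Y\in\RR^{(N+n)\times n}:Y^tY=I\}.
$$
Put $\omega=Y^tdY\in\so(n)$, $\nu=dY-Y\omega$ and $Q(X,X')=\frac12\tr X^tX'$. The $\Or(N+n)$-invariant metrics are
$$
Q(\sx\omega,\omega)+\tr(\nu\sy\nu^t),
$$
where $\sx$ and $\sy$ are positive operators on $\so(n)$ and $\RR^n$. If $\{X_i\}$ is an orthonormal basis for $Q(\sx\cdot,\cdot)$, then \cite[7.39]{Bss} reads
\begin{equation}\label{stiefel}
\begin{aligned}
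\Sc={}&(N+n-2)(N\tr\sy^{-1}+\tr\sx^{-1})-\tfrac N2\tr(\sx\circ\Lambda^2\sy^{-1})\\
&-\tfrac N2\sum_i\tr(\sy^{-1}X_i^t\sy X_i)-\tfrac14\sum_{i,j}Q(\sx[X_i,X_j],[X_i,X_j]).
\end{aligned}
\end{equation}

\section{Polynomial potentials}\label{nash-sec}

In \S\ref{nash-sec}--\S\ref{res-sec} we take $\rho=0$. In this section $H$ is trivial.

\begin{proposition}\label{poly}
Let $(B,g,f)$ satisfy $\Rc+\nabla^2f>0$ and $\int e^{-f}=1$. Then there are a polynomial $U$ on some $\RR^k$ and a non-degenerate solution $(g',f',\vp,c)$ on $B$ with potential $U$, such that $(g',f')$ is arbitrarily close to $(g,f)$.
\end{proposition}

\begin{proof}
Put $T=\Rc+\nabla^2f$. Recall that a map $\psi$ is {\it free} if the vectors $\partial_i\psi$ and $\partial_i\partial_j\psi$, $i\leq j$, are linearly independent at each point. Composing an embedding of $B$ with the monomials of degree at most two gives a free embedding $\psi$. We scale it so that $T-\la d\psi,d\psi\ra$ is a metric. By Nash's theorem \cite{N}, this metric is induced by a smooth embedding $\psi'$ in a Euclidean space. Then $\vp=(\psi,\psi'):B\to\RR^k$ is a free embedding which satisfies \eqref{E1}.

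With $\dive_f=e^f\dive e^{-f}$, the Bianchi identity and the equality $T=\la d\vp,d\vp\ra$ give
$$
d(\Sc+2\Delta f-|df|^2)=2\dive_fT=2\la\Delta_f\vp,d\vp\ra+d|d\vp|^2.
$$
So $u=|d\vp|^2-\Sc-2\Delta f+|df|^2$ satisfies $du=-2\la\Delta_f\vp,d\vp\ra$. Consequently, there is a smooth function $U_0$ near $\vp(B)$ with $U_0\circ\vp=u$ and $\nabla U_0\circ\vp=-2\Delta_f\vp$. Then $(g,f,\vp,0)$ is a solution for each of the potentials
$$
U_\tau=U_0+\tfrac\tau2\operatorname{dist}(\cdot,\vp(B))^2,\qquad\tau\in\RR.
$$
The corresponding operators are $L_\tau=L_0+\tau\Pi$, where $\Pi$ is the orthogonal projection onto the normal component of $\dot\vp$.

We claim that $L_\tau$ is injective for $\tau=\sqrt{-1}$. If $L_\tau v=0$, then the imaginary part of $\la L_\tau v,\bar v\ra$ shows that $\Pi v=0$. Hence $L_0v=0$, and so $E'v=0$ and $\cK^*v=0$. Since $\Pi v=0$, there is a vector field $X$ such that $v-\cK X=(h,\dot f,0,\dot c)$. This variation lies in $\Ker E'$, so the linearization of \eqref{E2} gives
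$$
h^{ij}\nabla_i\nabla_j\vp+\la\dive_fh-\tfrac12d\tr h+d\dot f,\,d\vp\ra=0.
$$
As $\vp$ is free, $h=0$ and $\dot f$ is constant. The normalization of $f$ gives $\dot f=0$, and \eqref{E3} gives $\dot c=0$. Thus $v\in\Ima\cK\cap\Ker\cK^*=0$.

By the analytic Fredholm theorem, $L_\tau$ is invertible outside a discrete set of values of $\tau$, hence for some real $\tau$. For this $\tau$ the solution is non-degenerate. We conclude by approximating $U_\tau$ by polynomials near $\vp(B)$ and applying Lemma \ref{ift}, (iii).
\end{proof}

\section{Degenerate critical points on homogeneous spaces}\label{jets-sec}

\subsection{Building blocks}
We use two kinds of homogeneous spaces. Each comes with equivariant maps of constant length one into Euclidean modules, which we call {\it basic maps}. They are eigenfunctions for every invariant metric.

\begin{enumerate}[{\small $\bullet$}]
\item The sphere $S^p$, $p\geq2$, with the group $\Or(p+1)$. The basic map is the inclusion in $\RR^{p+1}$. If $q$ is its eigenvalue, then $\Sc=(p-1)q$.

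\item The manifold $Z=V_2(\RR^8)$ with the group $\Or(8)\times\Or(1)^2$, where the second factor changes the signs of the columns $Y_1,Y_2$. The isotropy representation is the sum of three inequivalent non-trivial irreducible modules. The invariant metrics are given by $\sy=\operatorname{diag}(P_1^{-1},P_2^{-1})$ and $\sx=P_0^{-1}$. By \eqref{stiefel},
$$
\Sc=36(P_1+P_2)+6P_0-3\Big(\frac{P_1P_2}{P_0}+\frac{P_0P_1}{P_2}+\frac{P_0P_2}{P_1}\Big).
$$
The basic maps are $Y_1$, $Y_2$ and $(Y_1Y_2^t+Y_2Y_1^t)/\sqrt2$. They take values in $\RR^8$, $\RR^8$ and $\sym(\RR^8)$, twisted by the obvious signs. Their eigenvalues are
$$
q_1=6P_1+P_0,\qquad q_2=6P_2+P_0,\qquad q_3=6P_1+6P_2+4P_0.
$$
\end{enumerate}
In each of these modules, the vectors fixed by the isotropy group form a line.

On $Z$ we write $\Sc=s(q_1,q_2,q_3)$. This is a rational function with rational coefficients, homogeneous of degree one. Let $q^0$ correspond to $(P_1,P_2,P_0)=(5,5,2)$. At this point the gradient of $\Sc$ in the variables $P$ is $(\frac{57}2,\frac{57}2,\frac{75}4)$. Its second derivatives in the directions $(1,-1,0)$ and $(0,0,1)$ are $\frac{27}{25}$ and $-\frac{75}4$. Therefore
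\begin{equation}\label{q0}
ds(q^0)=\big(\tfrac18,\tfrac18,\tfrac{37}8\big),\qquad\text{and the Hessian $s''$ at $q^0$ is indefinite.}
\end{equation}

\subsection{The reduced potential}
Let $F_0$ be a product of blocks, with the product group. Let $w_a:F_0\to W_a$ be finitely many tensor products of basic maps of distinct factors. The eigenvalue $\lambda_a=|dw_a|^2$ is the sum of the corresponding $q$'s.

The isotropy representation of $F_0$ is multiplicity-free and has no trivial summand. So the invariant vector fields on $B\times F_0$ are those of $B$, and an invariant metric is given by a metric on $B$ and one positive function $\gamma_i$ on $B$ for each isotropy summand. An equivariant map $B\times F_0\to W_a$ has the form $\vp_a=b_aw_a$ with $b_a\in C^\infty(B)$.

By \eqref{red}, the functional \eqref{S} on $B\times F_0$ with potential $\sum m_a|\vp_a|^2$ is equal to the functional \eqref{S} on $B$ with potential
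\begin{equation}\label{Um}
\cU_m=\Sc_{F_0}+\sum_ab_a^2(m_a-\lambda_a).
\end{equation}
This function is defined on the Euclidean space with orthonormal coordinates $b_a$ and $\frac12\sqrt{d_i}\log\gamma_i$, where $d_i$ is the dimension of the $i$-th summand.

\begin{proposition}\label{jets}
Given $k\geq1$ and $D\geq2$, one can choose $F_0$, the maps $w_a$ and a vector $m^0$ with positive entries so that the following holds. For $m$ near $m^0$ there are local coordinates $(x,y)$, ranging over a neighborhood of $0$ in $\RR^k\times\RR^l$ and depending smoothly on $m$, in which
$$
\cU_m=U_m(x)+A(y).
$$
Here $A$ is a fixed non-degenerate quadratic form. The map which sends $m$ to the part of degrees $1,\dots,D$ of the Taylor series of $U_m$ at $0$ vanishes at $m^0$ and is a submersion there.
\end{proposition}

\begin{proof}
Consider the pairs $(v,\ell)$, where $v\in\mathbb Q^3$ has positive entries and $\ell$ is a linear form on $\RR^k$ with positive rational coefficients. Let $J(v,\ell)$ be the part of degrees $2,\dots,D$ of $s(q^0+\ell(x)v)$. For $v'\in\RR^3$, let $J'(v,\ell,v')$ be the part of degrees $1,\dots,D$ of $ds_{q^0+\ell(x)v}(v')$. If $v=q^0+\delta v'$ with $\delta$ small, then by homogeneity
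\begin{align*}
s(q^0+\ell v)&=(1+\ell)s(q^0)+\delta\ell\,ds_{q^0}(v')+\tfrac{\delta^2}2s''(v',v')\frac{\ell^2}{1+\ell}+O(\delta^3),\\
ds_{q^0+\ell v}(v')&=ds_{q^0}(v')+\delta s''(v',v')\frac{\ell}{1+\ell}+O(\delta^2).
\end{align*}
The powers $\ell^j$ span the homogeneous polynomials of degree $j$, and different degrees can be separated by scaling $\ell$. So the second formula shows that the $J'$ span the polynomials of degrees $1,\dots,D$. By the first formula and \eqref{q0}, a linear functional which is nonnegative on every $J(v,\ell)$ vanishes on the truncations of all the series $\ell^2/(1+\ell)$, and hence is zero. The convex cone generated by the $J(v,\ell)$ is therefore the whole space of polynomials of degrees $2,\dots,D$.

Choose finitely many pairs whose $J'$ span. The negative of the sum of their $J$'s is a nonnegative combination of linearly independent $J$'s. The coefficients are rational, since all these polynomials are. Clearing denominators, we get a finite list $(v_j,\ell_j)$, with repetitions, such that
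\begin{equation}\label{list}
\sum_jJ(v_j,\ell_j)=0,\qquad\text{and the $J'(v_j,\ell_j,v')$, $v'\in\RR^3$, span.}
\end{equation}
After rescaling $x$, we may write $v_{j\alpha}\ell_j(x)=\sum_in_{j\alpha i}x_i$ for $\alpha=1,2,3$, where each $n_{j\alpha i}$ is a positive multiple of $8$. Let $s_\alpha$ be the entries of $ds(q^0)$. By \eqref{q0}, the numbers
$$
p_i=1+\sum_{j,\alpha}n_{j\alpha i}(5-s_\alpha),\qquad i=1,\dots,k,
$$
are integers and $p_i\geq2$.

Let $F_0$ be the product of the spheres $S^{p_1},\dots,S^{p_k}$, of a copy $Z_j$ of $Z$ for each $j$, and of $n_{j\alpha i}$ {\it auxiliary} spheres $S^6$ of {\it type} $(j,\alpha,i)$ for each triple. We take the following maps $w_a$:
\begin{enumerate}[{\small $\bullet$}]
\item for each auxiliary sphere of type $(j,\alpha,i)$, the tensor product of its basic map with that of $S^{p_i}$;
\item for each $(j,\alpha)$, the tensor product of the $\alpha$-th basic map of $Z_j$ with those of all the auxiliary spheres of types $(j,\alpha,1),\dots,(j,\alpha,k)$.
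\end{enumerate}
As a base point we take $q=1$ on each sphere and $q^0$ on each $Z_j$. Let $m^0$ be the value of $\lambda=(\lambda_a)$ there, and write $q=1+x_i$ on $S^{p_i}$.

Then $(x,\lambda)$ are affine coordinates on the space of invariant metrics, and we put $U_m(x)=\Sc_{F_0}(x,m)$. For $\lambda=m^0$, we have $q=1-x_i$ on an auxiliary sphere of type $(j,\alpha,i)$, and $q=q^0+\ell_j(x)v_j$ on $Z_j$. So the linear part of $U_{m^0}$ vanishes by the choice of $p_i$, and its part of degrees $2,\dots,D$ vanishes by \eqref{list}. Varying $m_{j1},m_{j2},m_{j3}$ translates the point of $Z_j$ by an arbitrary $v'$. Hence the Taylor map is a submersion, again by \eqref{list}.

At the base point, $\partial\Sc_{F_0}/\partial\lambda_a$ equals $5-s_\alpha$ for the maps of the first kind and $s_\alpha$ for those of the second. These numbers are positive. With $\eta_a=m_a-\lambda_a$ we can thus write
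$$
\Sc_{F_0}=U_m(x)-\sum_a\eta_a\sigma_a(x,\eta,m),
$$
where the $\sigma_a$ are smooth and positive near the base point. Put $\eta_a'=b_a^2-\sigma_a$. Then $(x,\eta,\eta')$ are coordinates near $b_a=\sqrt{\sigma_a}$, and $\cU_m=U_m(x)+\sum\eta_a\eta_a'$.
\end{proof}

\section{Quadratic potentials}\label{res-sec}

We now magnify Proposition \ref{jets} so that $U_m$ turns into a given polynomial. The form $A$ then acquires a large factor. As it is indefinite, the linearized equation has small eigenvalues for many values of this factor, and these values must be avoided.

\begin{proposition}\label{quad}
Let $z_0=(g_0,f_0,\vp_0,c_0)$ be a non-degenerate solution on $B$ with $\rho=0$ and a polynomial potential $U$ on $\RR^k$. Then there are a homogeneous space $F_1$, which is a product of blocks, and a non-degenerate invariant solution on $B\times F_1$ with $\rho=0$ and potential $\sum m_a|\vp_a|^2$, $m_a>0$, whose induced pair on $B$ is arbitrarily close to $(g_0,f_0)$.
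\end{proposition}

\begin{proof}
{\it Step 1: rescaling.} Assume that $U(0)=0$, fix $D>\max\{2,\deg U\}$ and apply Proposition \ref{jets}. After linear changes of $x$ and of $y$, the Euclidean metric at the origin, for $m=m^0$, is $|dx-Tdy|^2+|dy|^2$ for some linear map $T$.

Let $\ee$ be small, $\tau\in[1,2]$ and $t=\tau\ee^{2-D}$. The coefficients of $\tau^{-1}\ee^DU(x/\ee)$ are smooth in $(\ee,\tau)$ and vanish at $\ee=0$. So there is a smooth $m=m(\ee,\tau)$, with $m(0,\tau)=m^0$, for which this is the Taylor polynomial of degree $D$ of $U_m-U_m(0)$. Then
$$
t\ee^{-2}\big(U_m(\ee x)-U_m(0)\big)=U(x)+O(\ee).
$$

When $\ee^{-2}$ is an integer $r$, let $F_1=F_0^r$. We use $r$ copies of the group of $F_0$ together with the permutations of the factors, and $r$ copies of each $W_a$. Passing from $F_0$ to $F_1$ multiplies both the potential \eqref{Um} and the Euclidean metric of its domain by $r$. Dividing the metric of $F_0$ by $t$ and replacing $m$ by $tm$ multiplies the potential by $t$. Write $(x,y)=\ee(\vp+Tw,w)$. The functional on $B\times F_1$ becomes
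\begin{equation}\label{Se}
\int_B\big(\Sc+|df|^2-|d\vp|^2-|dw|^2+U(\vp+Tw)+tA(w)+\ee R+c\big)e^{-f}-c,
\end{equation}
where $R$ is a smooth function of $(g,\vp,w,d\vp,dw,\ee,\tau)$ up to $\ee=0$. We also write $A$ for the symmetric matrix of the form $A$.

Let $z=(g,f,\vp,c)$, and let $\Phi=(\Phi_1,\Phi_2)$ be the gradient of \eqref{Se} with respect to $(z,w)$, minus $\cK\cK^*(z-z_0)$. Fix a large $p$. By Lemma \ref{ift}, (ii), it suffices to find, for each small $\ee$, a value of $\tau$ and a zero of $\Phi$ with invertible linearization, which tends to $(z_0,0)$ in $H^{p+2}$ as $\ee\to0$. Such a zero is smooth by ellipticity.

\smallskip
{\it Step 2: approximate solutions.} We have
$$
\Phi_2=\kappa\big(2\Delta_fw+2tAw+T^t\nabla U(\vp+Tw)\big)+O(\ee),
$$
where $\kappa$ is the density of $e^{-f}d\vol_g$ with respect to $e^{-f_0}d\vol_{g_0}$. After the substitution $w=\varpi/t$, the system $\Phi=0$ is smooth in $\ee$ up to $\ee=0$. There it reads
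$$
E(z)=\cK\cK^*(z-z_0),\qquad 2A\varpi+T^t\nabla U(\vp)=0.
$$
This has a solution $(z_0,\varpi_0)$. The linearization is triangular, with $L$ and $2A$ on the diagonal, so it is invertible on smooth sections. We can therefore solve $\Phi=0$ by a formal power series in $\ee$ whose coefficients are smooth on $B\times[1,2]$.

Given $J\geq1$, a truncation gives $(z_J,w_J)$ with $\Phi(z_J,w_J)=O(\ee^J)$. Both $(z_J-z_0,w_J)$ and its $\tau$-derivative are $O(\ee)$. These estimates hold in every $C^j$ norm. Below, the constants $C$ and the required smallness of $\ee$ may depend on $J$, but the exponents $n_1,n_2$ do not.

\smallskip
{\it Step 3: the linearization.} At $(z_J,w_J)$ we have
$$
\Phi'=\begin{bmatrix}L&P^*\\ P&2\Delta_{f_0}+2t\kappa A+P'\end{bmatrix}+O(\ee),\qquad\kappa=1+O(\ee),
$$
where $P$ and $P'$ have order zero and do not depend on $(\ee,\tau)$. For operators, $O(\ee)$ means that the operator and its $\tau$-derivative have norm $O(\ee)$ from $H^{j+2}$ to $H^j$, for $-1\leq j\leq p$. The upper left block is uniformly invertible. Its Schur complement is
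$$
\cH=2\Delta_{f_0}+2t\kappa A+P''+O(\ee),\qquad P''=P'-PL^{-1}P^*.
$$
This operator is self-adjoint on $L^2$ with domain $H^2$, and $\cH\leq\Delta_{f_0}+Ct$ as quadratic forms. Let $\nu_1(\tau)\geq\nu_2(\tau)\geq\cdots$ be its eigenvalues. By Weyl's law, at most $C\ee^{(2-D)d/2}$ of them reach $[-1,\infty)$ for some $\tau$, where $d=\dim B$.

Each $\nu_i$ is Lipschitz in $\tau$, and almost everywhere $\nu_i'=\la(\partial_\tau\cH)w,w\ra$ for some unit eigenvector $w$ with eigenvalue $\nu_i$ (see \cite{Ka}). Suppose that $|\nu_i|\leq1$. The eigenvalue equation gives $\|w\|_{H^2}\leq Ct$, and then, since $t\to\infty$,
$$
\|\Delta_{f_0}w+tAw\|_{L^2}\leq C(1+\ee t)=o(t).
$$
Pairing with $Aw$ and using that $A$ is invertible, we obtain $\|dw\|^2\geq t/C$. Pairing with $w$ gives $t\la Aw,w\ra=\|dw\|^2+o(t)$. Therefore
$$
\nu_i'=\tfrac{2t}\tau\la Aw,w\ra+O(\ee t)\geq t/C\geq1.
$$
It follows that, for $\delta<1$, the set of $\tau$ with $|\nu_i(\tau)|\leq\delta$ has measure at most $2\delta$. Take $\delta=\ee^{n_1}$ with $n_1>(D-2)d/2$. For small $\ee$, these sets do not cover $[1,2]$. So there is a $\tau$ for which $\|\cH^{-1}\|_{L^2\to L^2}\leq\ee^{-n_1}$.

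We combine this with the elliptic estimates
$$
\|w\|_{H^{j+2}}\leq C\big(\|\cH w\|_{H^j}+t\|w\|_{H^j}\big),\qquad0\leq j\leq p.
$$
They show that $\cH^{-1}$, and hence $(\Phi')^{-1}$, has norm at most $\ee^{-n_2}$ from $H^p$ to $H^{p+2}$, where $n_2$ only depends on $p$, $D$ and $d$.

\smallskip
{\it Step 4: the exact solution.} The second derivative of $\Phi:H^{p+2}\to H^p$ is bounded by $Ct$ on a fixed ball around $(z_0,0)$. Choose $J>2n_2+D$. The contraction principle then gives a zero of $\Phi$ at distance $O(\ee^{J-n_2})$ from $(z_J,w_J)$, at which $\Phi'$ is still invertible.
\end{proof}

\section{Fibres of large dimension}\label{stiefel-sec}

In this section $\rho>0$. For the potential $\sum m_a|\vp_a|^2$, equation \eqref{E2} says that $-\Delta_f\vp_a=m_a\vp_a$. We first make all the $m_a$ equal, and then show how to halve their common value.

Both steps use the following expansion. Let $\theta\geq\rho$ and $\beta=\sqrt{1-\rho/\theta}$. For a symmetric $n\times n$ matrix $u$ and an arbitrary one $\sigma$, put
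$$
\Theta=\exp(-2u/\sqrt N),\qquad b=\beta\sqrt N\,I+\sigma.
$$
As $N\to\infty$, we have, locally smoothly in $(u,\sigma)$,
\begin{multline}\label{exp}
N\theta\tr\Theta+2\rho\sqrt N\tr u+\theta\tr b^t(I-\Theta)b\\
=Nn\theta+2\rho|u|^2+4\theta\beta\la u,\sigma\ra+O(N^{-1/2}).
\end{multline}
Indeed, the coefficient of $2\sqrt N\tr u$ is $-\theta+\rho+\theta\beta^2=0$, and that of $|u|^2$ is $2\theta-2\theta\beta^2=2\rho$.

\begin{definition}\label{adm}
A non-degenerate solution with potential $m|\vp|^2$ is called $m$-{\it admissible} if there is an element $\iota\in H$ acting as $-I$ on $W$ such that:
\begin{enumerate}[(a)]
\item $m$ is not an eigenvalue of $-\Delta_f$ on $\iota$-invariant functions;
\item none of the numbers $m/2^i$, $i\geq1$, is an eigenvalue of $(M,g,f)$.
\end{enumerate}
\end{definition}

To check these conditions we use a consequence of the min-max principle. If two metrics, and two measures, agree up to factors $1+o(1)$, then so do all their ordered eigenvalues, uniformly in the index. The same holds on $\iota$-invariant functions.

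\subsection{Making the eigenvalues equal}

\begin{lemma}\label{shift}
Let $(g,f,\vp,c)$ be a non-degenerate solution on $M$ with potential $\sum m_a|\vp_a|^2$, and let $\Sigma$ be its set of eigenvalues. Let $\mu$ satisfy $\rho<m_a<\mu/2$ for all $a$, and put $\theta_a=\mu-m_a$. Assume that:
\begin{enumerate}[{\rm (i)}]
\item $\Sigma$ contains neither $2\rho$ nor any of the numbers
$$
\rho+\big(\rho^2+4\theta_a(\theta_a-\rho)+4m_a(m_a-\rho)\big)^{1/2};
$$
\item for $\nu\in\Sigma$ and integers $j_a,j_a'\geq0$, the number $\nu+\sum(j_a\theta_a+j_a'm_a)$ is different from $\mu/2^i$ for all $i\geq1$, and it is different from $\mu$ if $\sum j_a$ is even.
\end{enumerate}
Then there is a $\mu$-admissible solution on the product of $M$ with some spheres, whose induced pair on $M$ is arbitrarily close to $(g,f)$.
\end{lemma}

\begin{proof}
We add a factor $S^N\times S^{N'}$, with its two orthogonal groups, for each $a$, and we omit the index $a$. Put $\beta^2=1-\rho/\theta$ and $\beta'^2=1-\rho/m$. Let $N\to\infty$, and let $N'$ be the integer part of $N\beta^2/\beta'^2$.

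An invariant metric is a warped product over $M$. We write the first eigenvalues of the two spheres as $\theta\Theta$ and $m\Theta'$, where $\Theta=\exp(-2u/\sqrt N)$ and $\Theta'=\exp(-2u'/\sqrt{N'})$. Let $Y$ and $Y'$ be the position vectors. The new fields are
$$
\vp\otimes Y\qquad\text{and}\qquad b\,Y\otimes Y',\qquad b=\beta\sqrt N+\sigma=\beta'\sqrt{N'}+\sigma+o(1),
$$
and the new potential is $\mu$ times the square of the norm. Every equivariant map into these modules has this form, with $\vp$ and $\sigma$ defined on $M$.

By \eqref{red}, we obtain the functional \eqref{S} on $M$ for the fields $(\vp,u,u',\sigma)$, with potential
\begin{multline*}
(N-1)\theta\Theta+(N'-1)m\Theta'+2\rho(\sqrt Nu+\sqrt{N'}u')\\
+(\mu-\theta\Theta)|\vp|^2+b^2\big(\theta(1-\Theta)+m(1-\Theta')\big).
\end{multline*}
By \eqref{exp}, it converges up to constants to
$$
m|\vp|^2+2\rho(u^2+u'^2)+4\sigma(\theta\beta u+m\beta'u').
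$$
The eigenvalues of the quadratic form in $(u,u',\sigma)$ are the two numbers in (i) and a negative one. By Remark \ref{free} and Lemma \ref{ift}, (iii), there are non-degenerate solutions for large $N$ which converge to the given one, extended by $u=u'=\sigma=0$.

Their metrics and measures agree up to factors $1+o(1)$ with the product ones. The harmonics of degree $j$ on $S^N$ have eigenvalue $\theta j(j+N-1)/N$, which is at least $j\theta$ and tends to $j\theta$, and similarly for $S^{N'}$. Let $\iota$ be the antipodal map on all the unprimed spheres. It acts as $-I$ on the new fields, and admissibility follows from (ii).
\end{proof}

\subsection{Halving the eigenvalue}

\begin{proposition}\label{half}
Let $(g,f,\vp,c)$ be an $m$-admissible solution on $M$, where $m\geq2\rho$, and let $\RR^n=W\oplus\RR$ with $H$ acting trivially on $\RR$. For large $N$, the manifold $M'=M\times V_n(\RR^{N+n})$ carries an $H\times\Or(N+n)$-invariant solution such that:
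\begin{enumerate}[{\rm (i)}]
\item its induced pair on $M$ tends to $(g,f)$ as $N\to\infty$;
\item if $m>2\rho$, it is $m/2$-admissible;
\item if $m=2\rho$, it has no field $\vp$, that is, it satisfies $\Rc(\hat g)+\nabla^2\hat f=\rho\hat g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\theta=m/2$. The group $H$ acts on $(N+n)\times n$ matrices from the right, through $\Or(n)$. The invariant metrics on $M'$ are
$$
\hat g=g+Q\big(\sx(\omega+\alpha),\omega+\alpha\big)+\tr(\nu\sy\nu^t),
$$
where $\sx$, $\sy$ and the $\so(n)$-valued $1$-form $\alpha$ are defined on $M$ and are $H$-equivariant. If $m>2\rho$, we take a field with values in $\RR^{(N+n)\times n}$ and potential $\theta|\cdot|^2$. By equivariance it has the form $Yb$, where $b$ is an $n\times n$ matrix function on $M$. If $m=2\rho$, then $\beta=0$ and we simply omit $b$ and $\sigma$ in what follows. We use the variables $(u,\xi,a,\sigma)$ defined by
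$$
\sy=\tfrac N\theta\Theta^{-1},\qquad\sx=\tfrac{2N}\theta e^{2\xi},\qquad\alpha=a/\sqrt N,\qquad b=\beta\sqrt N\,I+\sigma.
$$

\smallskip
{\it The limit functional.} Up to constants, and up to terms which tend to zero locally smoothly as functions of the $1$-jets, we have
\begin{align*}
\Sc_F&=N\theta\tr\Theta-\theta\tr e^{2\xi},\\
2\rho\log\vol(F)&=2\rho\sqrt N\tr u+2\rho\tr\xi,\\
\tfrac14|\Omega|^2&=\tfrac1{2\theta}\textstyle\sum_{i,j}Q(e^{2\xi}da_{ij},da_{ij}),\\
\tfrac14|D\gamma|^2&=|du|^2+\tfrac14|e^{-\xi}(de^{2\xi})e^{-\xi}|^2,
\end{align*}
where $F$ is the Stiefel fibre. The first line follows from \eqref{stiefel}: the last sum there is $O(1/N)$, and the preceding one cancels $(N+n-2)\tr\sx^{-1}$ in the limit. Moreover,
$$
|d(Yb)|^2=|db-\alpha b|^2+\sum_i|X_ib|^2+N\tr(b^t\sy^{-1}b),
$$
and so, in the same sense,
$$
\theta|Yb|^2-|d(Yb)|^2=\theta\tr b^t(I-\Theta)b-|d\sigma-\beta a|^2-(\theta-\rho)\tr e^{-2\xi}.
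$$

Let $\sigma_+$ and $\sigma_-$ be the symmetric and skew-symmetric parts of $\sigma$. By \eqref{exp}, the terms involving $\Theta$ and $\tr u$ add up to $2\rho|u|^2+4\theta\beta\la u,\sigma_+\ra$. The eigenvalues of this form are the roots of
$$
X^2-2\rho X-4\theta(\theta-\rho)=(X-m)(X-2\rho+m).
$$
A rotation $(u,\sigma_+)\mapsto(\psi,\psi')$ diagonalizes it. If $m=2\rho$, then $\psi=u$ and there is no $\psi'$. By \eqref{red}, the functionals on $M'$ converge to the functional on $M$ with integrand $e^{-f}$ times
\begin{equation}\label{lim}
\begin{aligned}
&\Sc+|df|^2+2\rho f+c-|d\psi|^2+m|\psi|^2\\
&-|d\psi'|^2-(m-2\rho)|\psi'|^2\\
&-\tfrac14|e^{-\xi}(de^{2\xi})e^{-\xi}|^2+\tr\big(2\rho\xi-\theta e^{2\xi}-(\theta-\rho)e^{-2\xi}\big)\\
&-|d\sigma_--\beta a|^2-\tfrac1{2\theta}\textstyle\sum_{i,j}Q(e^{2\xi}da_{ij},da_{ij}).
\end{aligned}
\end{equation}

An invariant vector field on $M'$ is the sum of one on $M$ and of a field $Y\eta/\sqrt N$, where $\eta:M\to\so(n)$ is equivariant. The latter changes $a$ by $d\eta$ and $\sigma$ by $\beta\eta$, and fixes the other variables, up to $O(N^{-1/2})$. So we have a convergent sequence of gauge functionals.

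\smallskip
{\it A non-degenerate critical point.} As an $H$-module,
$$
\sym(\RR^n)=W\oplus\sym(W)\oplus\RR.
$$
Take $\psi=\vp$ in the first summand, and let $\psi'$, $\xi$, $a$, $\sigma_-$ vanish. The potential of $\xi$ in \eqref{lim} has derivative $2\rho-2\theta+2(\theta-\rho)=0$ at $\xi=0$. So this is a critical point, and the Hessian is the direct sum of the Hessians of the four lines. The critical point is elliptic, since the only new non-scalar unknown is $a$, whose operator $d^*d$ is complemented by the term $dd^*$ of $\cK\cK^*$.

The element $\iota$ acts trivially on $\sym(W)\oplus\RR$, so the equivariant maps into this module are $\iota$-invariant. By Definition \ref{adm}, (a) and Remark \ref{free}, the first line is non-degenerate. The Hessians of the second and third lines are negative definite.

The Hessian of the fourth line is negative semidefinite, and its kernel is given by $da=0$ and $d\sigma_-=\beta a$. If $\beta>0$, such a pair is the gauge variation of $\eta=\sigma_-/\beta$. If $\beta=0$, we use that $\Rc+\nabla^2f>0$ on $M$ by \eqref{E1}, so that $\pi_1(M)$ is finite (see \cite[Theorem 1]{Lo}). Hence $a=d\eta$, and $\eta$ can be made equivariant by averaging.

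The critical point is thus non-degenerate. Lemma \ref{ift}, (iii) provides non-degenerate solutions on $M'$ which satisfy (i) and (iii).

\smallskip
{\it Admissibility.} Let $m>2\rho$ and $\iota'=-I\in\Or(N+n)$. The metric and the measure on $M'$ agree up to factors $1+o(1)$ with those of the product of $(M,g,f)$ and the Stiefel manifold with $\sx=2N/\theta$ and $\sy=N/\theta$. On the latter,
$$
-\Delta=\tfrac\theta N\big(C_{N+n}-\tfrac12C_n\big),\qquad0\leq C_n\leq C_{N+n},
$$
where $C_j$ is the Casimir operator of $\so(j)$ with respect to $Q$.

By the branching rule, an irreducible $\SO(N+n)$-module with an $\SO(N)$-fixed vector has highest weight $(l_1,\dots,l_n,0,\dots,0)$. It is contained in the tensor power of degree $l=\sum l_i$ of the standard module. On it we therefore have
$$
C_{N+n}=\sum l_i(l_i+N+n-2i)\geq l(N-n),\qquad C_n\leq n^2l^2.
$$
We use the bound on $C_n$ for $l\leq3$, and $C_n\leq C_{N+n}$ for $l\geq4$. It follows that the eigenvalues are at least $\theta-o(1)$ for $l=1$, and at least $2\theta-o(1)$ for $l\geq2$. The functions with $l=1$ are linear in $Y$, so they are odd under $\iota'$.

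Thus the eigenvalues of the product below $\theta-o(1)$ are eigenvalues of $M$. So are those below $2\theta-o(1)$ with an $\iota'$-invariant eigenfunction. Definition \ref{adm}, (b) for $M$ now gives both (a) and (b) for $M'$ and $m/2$, when $N$ is large. Only finitely many $i$ have to be considered, because the positive eigenvalues are bounded away from zero.
\end{proof}

\section{Proofs of the main results}\label{proof-sec}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\dim B>0$ and $\int e^{-f}=1$. Propositions \ref{poly} and \ref{quad} give a non-degenerate invariant solution on $M=B\times F_1$ with $\rho=0$ and potential $\sum m_a|\vp_a|^2$, $m_a>0$. Let $\Sigma$ be its set of eigenvalues.

Choose $\mu>2\max m_a$ such that condition (ii) of Lemma \ref{shift} holds and
$$
2\big((\mu-m_a)^2+m_a^2\big)^{1/2}\notin\Sigma\qquad\text{for all }a.
$$
This excludes only countably many values of $\mu$. Indeed, the coefficient of $\mu$ in the number appearing in (ii) is the integer $\sum j_a$, which is never $2^{-i}$, and is not $1$ when it is even.

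Let $\rho=2^{-k}\mu$ with $k$ large. By Lemma \ref{ift}, (iii), there is a nearby non-degenerate solution with this $\rho$ and the same potential. Its eigenvalues converge to those in $\Sigma$ as $k\to\infty$. So all the hypotheses of Lemma \ref{shift} hold for large $k$, and $2\rho$ is smaller than the first positive eigenvalue of $M$. We fix such a $k$.

Lemma \ref{shift} gives a $2^k\rho$-admissible solution. Applying Proposition \ref{half} $k$ times, we obtain a metric $\hat g$ and a function $\hat f$ on $B\times F$ with
$$
\Rc(\hat g)+\nabla^2\hat f=\rho\hat g.
$$
Here $F$ is a product of simply connected spheres and Stiefel manifolds. The pair $(\hat g,\hat f)$ is invariant under a compact group $G$, which acts trivially on $B$ and transitively on $F$. Each step changes the induced pair on $B$ by as little as we wish. So the final pair $(g',f')$ is arbitrarily close to $(g,f)$, and its first positive eigenvalue is larger than $2\rho$.

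Subtracting the trace of \eqref{E1} from \eqref{E3} shows that $\Delta_{\hat f}\hat f+2\rho\hat f$ is constant. But $\hat f$ is a function on $B$, and $\Delta_{\hat f}$ acts on such functions as the operator $\Delta_{f'}$ of $(B,g')$. Since $2\rho$ is not an eigenvalue of $(B,g',f')$, the function $\hat f$ is constant. Hence $\Rc(\hat g)=\rho\hat g$, and the volume of the orbits is proportional to $e^{-f'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unst}]
Let $M$ be a point and $W=0$. Then $\cS=(2\rho f+c)e^{-f}-c$ has a non-degenerate critical point, which is $m$-admissible for every $m>0$. Take $m=2^k\rho$ and apply Proposition \ref{half} $k$ times. Every manifold obtained is homogeneous, so $\hat f$ is constant and the last metric is Einstein.

For a homogeneous solution, let $\Lambda$ be the maximum of
$$
\frac{\cS''(v,v)}{\frac12|h|^2+2|\dot\vp|^2}
$$
over the nonzero invariant variations $v=(h,\frac12\tr h,\dot\vp,0)$. In the proof of Proposition \ref{half}, consider a variation of $(g,f,\psi)$ alone, with $\dot f=\frac12\tr h$. It defines a variation of the same kind on $M'$. As $N\to\infty$, its Hessian tends to that of the first line of \eqref{lim}, and the denominator tends to
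$$
\tfrac12|h|^2+2|\dot u|^2+2|\dot\sigma|^2=\tfrac12|h|^2+2|\dot\psi|^2.
$$
At the first step this gives $\Lambda\geq m-o(1)$. At each later step it shows that $\Lambda$ decreases by at most $o(1)$. So we may assume that $\Lambda>(2^k-1)\rho$ for the final Einstein metric $g$.

There, $\cS''$ is the Hessian of $\Sc+2\rho\log\vol$ on the space of $G$-invariant metrics. The invariant symmetric tensors split into trivial variations, multiples of $g$ and TT-tensors (see \cite[\S2]{LL}). This splitting is orthogonal for both the inner product and the Hessian. The Hessian is respectively $0$, $\rho|h|^2$ and $\frac12\la(2\rho-\Delta_L)h,h\ra$ on the three summands. Hence
$$
(2^k-1)\rho<\Lambda\leq\max\{2\rho,\,2\rho-\lambda_L^G\}.
$$
For $k\geq2$ this gives $\lambda_L^G<(3-2^k)\rho$.
\end{proof}

\end{document}
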